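\documentclass{amsproc}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}

\numberwithin{equation}{section}
\DeclareMathOperator{\IMG}{IMG}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand\C{\mathbb{C}}
\newcommand\Chat{\widehat{\mathbb{C}}}
\newcommand\D{\mathbb{D}}
\newcommand\R{\mathbb{R}}
\newcommand\HH{\mathcal{H}}
\newcommand\Sing{\mathbf{S}}
\newcommand\PP{\mathbf{P}}
\newcommand\SG{\mathrm{SG}}
\newcommand{\qedcited}{\hfill\ensuremath{\triangle}}

\begin{document}

\title{Amenability of Iterated Monodromy Groups of Meromorphic Maps}
\author{Claude}
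\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the iterated monodromy group of a post-singularly finite meromorphic map is amenable if and only if its monodromy group is amenable. In particular, every post-critically finite rational map has an amenable iterated monodromy group, even when its Julia set is the whole sphere. For a class of maps that contains the exponential, tangent, cosine and Weierstrass families, the groups are amenable but not elementary subexponentially amenable. The main tool is the conformal invariance of the Dirichlet energy of equivariant maps to Hilbert spheres.
\end{abstract}

\maketitle

\section{Introduction}

A post-singularly finite holomorphic map gives rise to a self-similar group, its iterated monodromy group \cite{Nek05}. Whether these groups are amenable has been asked since they were introduced. The answer is positive for the Basilica group \cite{BV05}, for all post-critically finite polynomials \cite{BKN10}, and for further classes of rational maps \cite{JNS16,NPT}. The strongest result for rational maps is due to Matte Bon, Nekrashevych and Zheng \cite{MNZ23}. They show that finitely generated contracting groups whose limit space has conformal dimension less than $2$ are Liouville, hence amenable. This covers the sub-hyperbolic rational maps whose Julia set is not the whole sphere, and leaves open the case where it is.

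The transcendental theory was begun by Reinke \cite{Rei24}, who proved that the iterated monodromy groups of exponential maps are amenable but not elementary subexponentially amenable. He then showed that the iterated monodromy group of a post-singularly finite entire function is amenable exactly when its monodromy group is \cite{Rei22}. His proofs describe the groups by automata of bounded activity and apply the criterion of \cite{Rei20}. Functions with poles, such as the tangent maps, are proposed as a next step in \cite{Rei24}.

In this paper we treat all of these maps at once. We show that \emph{the iterated monodromy group of a post-singularly finite meromorphic map, rational or transcendental, is amenable if and only if its monodromy group is amenable}. The condition is necessary because the monodromy group is a quotient, and it can fail for entire functions \cite{Rei22}. It always holds in finite degree, so \emph{the iterated monodromy group of every post-critically finite rational map is amenable}. We also extend the second half of the theorem of \cite{Rei24} to all transcendental maps whose fibers are the orbits of a group of Euclidean motions.

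The proof uses no automata. We consider equivariant maps from the universal cover to the unit spheres of representations weakly contained in the regular one, and try to minimize their energy. The tensor product of such a map over all inverse branches of $f^n$ is a map of the same kind, and conformal invariance shows that its energy is no larger. So the tensor product of an almost minimizer is an almost minimizer, and its matrix coefficients $F$ almost satisfy $\Delta F=-eF$, where $e$ is the energy density. For large $n$ the product structure gives a second approximate equation for a diagonal coefficient, $\Delta\log F=-e$. Together they force $F$ to be almost constant, and this produces almost invariant vectors.

Comparing a self-similar group with the product of its sections is the idea behind the entropy arguments of \cite{BV05,Kai05,MNZ23}. Product vectors of small total energy are used to prove amenability in \cite{JM13,JNS16}. The energy of equivariant maps from surfaces to Hilbert spheres is studied, for other purposes, in \cite{Son24,CLS25}. In our setting the energy need not contract under the recursion, and the new step is to use the case of equality.

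Section~2 contains the estimates on inverse branches, and section~3 the facts we need about level stabilizers. In section~4 we introduce the energy, and in section~5 we construct the tensor products. These are combined in section~6 to prove the amenability criterion, see Theorem~\ref{thm:main} and Corollary~\ref{cor:rational}. The extension of the theorem of \cite{Rei24} is Theorem~\ref{thm:galois}. Section~7 lists what remains open.

\section{Dynamics of Meromorphic Maps}

\subsection{Partial self-coverings}
We refer to \cite{Ber93} for background on meromorphic dynamics.

\begin{definition}
A \emph{meromorphic map} is a rational map $f\colon\Chat\to\Chat$ of degree at least two or a transcendental meromorphic function $f\colon\C\to\Chat$. Let $\Sing(f)\subset\Chat$ be the closure of the set of its critical and asymptotic values. Let $\PP(f)$ be the closure of the union of the forward orbits of the points of $\Sing(f)$, where an orbit stops if it reaches a point at which $f$ is undefined. We call $f$ \emph{post-singularly finite} if $\PP(f)$ is finite.
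\end{definition}

A meromorphic map is a covering over $\Chat\setminus\Sing(f)$. So a post-singularly finite map gives an example of the following notion, with $P=\PP(f)$.

\begin{definition}
Let $P\subset\Chat$ be finite and $Y=\Chat\setminus P$. A \emph{holomorphic partial self-covering} of $Y$ is a holomorphic covering map $f\colon Y_1\to Y$, where $Y_1$ is a non-empty open subset of $Y$.
\end{definition}

We put $Y_{n+1}=f^{-1}(Y_n)$, so that $f^n\colon Y_n\to Y$ is a covering. We fix $t\in Y$ and write $L_n=f^{-n}(t)$, a finite or countable set. The \emph{monodromy group} $\Mon(f)$ is the image of $\pi_1(Y,t)$ in $\Sym(L_1)$. The \emph{iterated monodromy group} $\IMG(f)$ is its image in the permutation group of $\bigsqcup_n L_n$.

If $|P|\le2$, then $\pi_1(Y,t)$ is abelian. If $|P|\ge3$ and $Y_1=Y$, then $f$ is a local isometry of a hyperbolic surface of finite area, so it has degree one. In both cases $\IMG(f)$ is abelian. \emph{Until the end of section~5 we assume that $|P|\ge3$ and $Y_1\ne Y$.}

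\subsection{Inverse branches}
Let $q\colon\D\to Y$ be a holomorphic universal covering with $q(0)=t$. For $v\in L_n$ there is a unique holomorphic map $\phi_v\colon\D\to Y_n$ with
\[
f^n\circ\phi_v=q,\qquad \phi_v(0)=v .
\]
We write $\phi^\sharp=2|\phi'|/(1+|\phi|^2)$ for the spherical derivative. For $0<r<1$ we put
\[
D_r=\{|z|\le r\},\qquad a_v(r)=\max_{D_r}\phi_v^\sharp .
\]
Let $m(r)<\infty$ be the largest number of points in $D_r$ of a fiber of $q$. Then
\begin{equation}\label{eq:mult}
L_n\times D_r\to Y_n,\quad (v,z)\mapsto\phi_v(z)\qquad\text{is at most $m(r)$-to-one.}
\end{equation}
Indeed, $y=\phi_v(z)$ implies $q(z)=f^n(y)$, and $y$ and $z$ determine $v$ by uniqueness of lifts.

The second part of the next lemma is a version of the classical shrinking lemma, compare \cite{LM97}.

\begin{lemma}\label{lem:branches}
Let $0<r<1$.
\begin{enumerate}
\item There is a constant $C_r$ with $\sum_{v\in L_n}a_v(r)^2\le C_r$ for all $n$.
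\item We have $\sup_{v\in L_n}a_v(r)\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $r<r'<1$. By Montel's theorem the holomorphic maps $\D\to Y$ form a normal family. So there is $0<\rho<r'-r$ such that, for all $v$ and all $z\in D_r$, the image $\phi_v(B(z,\rho))$ lies in the hemisphere centered at $\phi_v(z)$. After a rotation of the sphere we have $\phi_v(z)=0$ and $|\phi_v|\le1$ on $B(z,\rho)$, so that $|\phi_v'|\le\phi_v^\sharp$ there. The mean value inequality gives
\[
\phi_v^\sharp(z)^2=4|\phi_v'(z)|^2\le\frac4{\pi\rho^2}\int_{D_{r'}}(\phi_v^\sharp)^2 .
\]
By \eqref{eq:mult}, the sum of these integrals over $v\in L_n$ is at most $4\pi m(r')$.

(2) Otherwise there are $n_1<n_2<\cdots$ and $v_j\in L_{n_j}$ such that $\phi_{v_j}$ converges locally uniformly to a non-constant map $\phi$. By Hurwitz's theorem $\phi$ takes values in $Y$. Choose $z_*$ with $\phi^\sharp(z_*)\ne0$ and put $y=\phi(z_*)$. For large $j$ there are points $z_j\to z_*$ with $\phi_{v_j}(z_j)=y$. Hence all iterates of $f$ are defined at $y$, and $f^{n_j}(y)=q(z_j)\to q(z_*)$. Differentiating $f^{n_j}\circ\phi_{v_j}=q$ at $z_j$ shows that $\|Df^{n_j}(y)\|$ is bounded, where norms refer to the hyperbolic metric $\rho_Y$ of $Y$.

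Now choose $b\in Y\setminus Y_1$. Since $f$ is a covering, every $x\in Y_1$ satisfies
\[
\|Df(x)\|=\frac{\rho_{Y_1}(x)}{\rho_Y(x)}\ge\frac{\rho_{Y\setminus\{b\}}(x)}{\rho_Y(x)}>1 .
\]
The last quotient is continuous on $Y\setminus\{b\}$ and tends to infinity at $b$. So it is bounded below by a constant greater than $1$ near $q(z_*)$. The orbit of $y$ accumulates at $q(z_*)$, and the chain rule gives $\|Df^n(y)\|\to\infty$, a contradiction.
\end{proof}

\section{Iterated Monodromy Groups}

\subsection{Sections}
We identify $\pi_1(Y,t)$ with the deck group $\Gamma$ of $q$. The monodromy action of $\Gamma$ on $L_n$ is then given by $\phi_{\gamma(v)}=\phi_v\circ\gamma^{-1}$. Let $K_n$ be its kernel, with $K_0=\Gamma$, and let $K=\bigcap_nK_n$. The groups $K_n$ decrease, and
\[
\Mon(f)=\Gamma/K_1,\qquad G\coloneqq\IMG(f)=\Gamma/K .
\]
For every $v$ choose a holomorphic map $\psi_v\colon\D\to\D$ with $q\circ\psi_v=\phi_v$.

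\begin{definition}
The \emph{section} of $\gamma\in\Gamma$ at $v\in L_n$ is the unique $\gamma_{|v}\in\Gamma$ with
\begin{equation}\label{eq:section}
\psi_{\gamma(v)}\circ\gamma=\gamma_{|v}\circ\psi_v .
\end{equation}
\end{definition}

It exists because $\psi_{\gamma(v)}\circ\gamma$ and $\psi_v$ are both lifts of $\phi_v$. We have the cocycle rule $(\gamma\delta)_{|v}=\gamma_{|\delta(v)}\delta_{|v}$. In particular, $\gamma\mapsto\gamma_{|v}$ is a homomorphism on $K_n$.

\begin{lemma}\label{lem:kernels}
Let $\gamma\in K_n$. Then $\gamma\in K_{n+m}$ if and only if $\gamma_{|v}\in K_m$ for all $v\in L_n$. Hence $\gamma\in K$ if and only if $\gamma_{|v}\in K$ for all $v\in L_n$.
\end{lemma}

\begin{proof}
For $v\in L_n$ and $w\in L_m$, the map $\phi_w\circ\psi_v$ is a lift of $q$ under $f^{n+m}$. For fixed $v$, its value at $0$ runs through $f^{-m}(v)$ bijectively as $w$ varies. This identifies $L_{n+m}$ with $L_n\times L_m$. By \eqref{eq:section} we have $\phi_{\gamma_{|v}(w)}\circ\psi_{\gamma(v)}\circ\gamma=\phi_w\circ\psi_v$, so $\gamma$ acts by $(v,w)\mapsto(\gamma(v),\gamma_{|v}(w))$.
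\end{proof}

\subsection{Level stabilizers}
In infinite degree the sections define an embedding into an unrestricted wreath product, and such products do not preserve amenability. The following lemma deals with this.

\begin{lemma}\label{lem:cyclic}
Let $H\le K_n$ be finitely generated. Then the group $H_{|v}=\{\gamma_{|v}\colon\gamma\in H\}$ is cyclic for all but finitely many $v\in L_n$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_k$ generate $H$, and choose $r$ with $\gamma_i(0)\in D_r$ for all $i$. By Lemma~\ref{lem:branches}(1), for all but finitely many $v$ the set $\phi_v(D_r)$ lies in an open spherical disc $B$ that contains at most one point of $P$. Let $\widetilde B$ be the component of $q^{-1}(B\setminus P)$ containing $\psi_v(D_r)$. The element $(\gamma_i)_{|v}$ sends $\psi_v(0)$ to $\psi_v(\gamma_i(0))$, so it stabilizes $\widetilde B$. The stabilizer of $\widetilde B$ is a quotient of $\pi_1(B\setminus P)$, hence cyclic.
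\end{proof}

\begin{lemma}\label{lem:levels}
If $\Mon(f)$ is amenable, then $\Gamma/K_n$ is amenable for all $n$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma/K_n$ is amenable. By Lemma~\ref{lem:kernels}, the group $K_1/K_{n+1}$ embeds in $(\Gamma/K_n)^{L_1}$. By Lemma~\ref{lem:cyclic}, each of its finitely generated subgroups embeds in the product of a finite power of $\Gamma/K_n$ and an abelian group. So $K_1/K_{n+1}$ is amenable, and so is its extension $\Gamma/K_{n+1}$.
\end{proof}

\section{Energy of Equivariant Maps}

\subsection{Tempered representations}
Our Hilbert spaces are real and our representations are orthogonal. A representation of a countable group is \emph{tempered} if its complexification is weakly contained in the regular representation. We use the following standard properties, see \cite[Appendices E--G]{BHV08}.

\begin{fact}\label{fact:tempered}
Let $\pi$ be a representation of a countable group $J$.
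\begin{enumerate}
\item Direct sums, restrictions to subgroups and outer tensor products of tempered representations are tempered.
\item If $J$ is amenable, then $\pi$ is tempered. For any $J$ and any amenable subgroup $C$, the representation $\ell^2(J/C)$ is tempered.
\item If the restriction of $\pi$ to every finitely generated subgroup is tempered, then $\pi$ is tempered.
\item If $N$ is normal in $J$, the quotient $J/N$ is amenable and $\pi|_N$ is tempered, then $\pi$ is tempered.
\item Suppose that for every finite $S\subset J$ and every $\varepsilon>0$, some tempered representation has a unit vector moved by less than $\varepsilon$ by each element of $S$. Then $J$ is amenable.\qedcited
\end{enumerate}
\end{fact}

Here (3) holds because the regular norm of an element of the group ring can be computed in the subgroup generated by its support. For (4), note that $\pi$ is weakly contained in $\pi\otimes\ell^2(J/N)=\operatorname{Ind}_N^J(\pi|_N)$.

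\subsection{Fields}
We regard representations of $G$ also as representations of $\Gamma$. For a map $u$ from $\D$ to a Hilbert space we write $|\nabla u|^2=\|\partial_xu\|^2+\|\partial_yu\|^2$. Integrals over subsets of $\D$ are taken with respect to Euclidean area.

\begin{definition}
A \emph{field} consists of a tempered representation $\pi$ of $G$ on a Hilbert space $\HH$ and a $C^1$ map $u\colon\D\to\HH$ with
\[
\|u(z)\|=1,\qquad u(\gamma z)=\pi(\gamma)u(z)\qquad(z\in\D,\ \gamma\in\Gamma).
\]
The measure $|\nabla u|^2\,dx\,dy$ is $\Gamma$-invariant, so it descends to a measure $\mu_u$ on $Y$. The \emph{energy} of the field is $E(u)=\mu_u(Y)$, and $E_*$ denotes the infimum of the energies of all fields.

A field is \emph{tame} if it is smooth and $\mu_u$ has compact support in $Y$.
\end{definition}

We also write $E$ for the energy of equivariant maps that do not have unit length.

\begin{lemma}\label{lem:tame}
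The number $E_*$ is finite, and it is the infimum of the energies of tame fields.
\end{lemma}

\begin{proof}
Fields exist. To see this, take a smooth function $\theta\ge0$ on $\D$ whose $\Gamma$-translates form a locally finite partition of unity, and normalize the map $z\mapsto\sum_{\gamma\in\Gamma}\theta(\gamma^{-1}z)\delta_{\gamma K}\in\ell^2(G)$. So it suffices to find, for a field $u$ and $\varepsilon>0$, a tame field of energy at most $E(u)+\varepsilon$.

Choose punctured discs $B_p\subset Y$ around the points $p\in P$ with disjoint closures, and coordinates $0<|\zeta|<1$ on them. Let $\widetilde B_p$ be a component of $q^{-1}(B_p)$, and let $C_p$ be the image in $G$ of its cyclic stabilizer. Define $c_p\colon q^{-1}(B_p)\to\ell^2(G/C_p)$ to be $\delta_{\gamma C_p}$ on $\gamma\widetilde B_p$. This map is equivariant and locally constant.

Fix a smooth function $\beta$ on $\R$ that equals $0$ on $(-\infty,1]$ and $\pi/2$ on $[2,\infty)$. For $T>0$ define $\alpha\colon Y\to\R$ to be $\beta(-T^{-1}\log|\zeta|)$ on each $B_p$ and $0$ elsewhere. Its Dirichlet integral is $O(1/T)$. Regard $\alpha$ as a function on $\D$ and put
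\[
u'=(\cos\alpha)\,u\oplus\bigoplus_{p\in P}(\sin\alpha)\,c_p ,
\]
where the summand with index $p$ is zero outside $q^{-1}(B_p)$. By Fact~\ref{fact:tempered}(1) and (2) this is a field. It is locally constant over a neighborhood of $P$, and $|\nabla u'|^2=\cos^2\alpha\,|\nabla u|^2+|\nabla\alpha|^2$. So $E(u')\le E(u)+O(1/T)$.

It remains to smooth $u'$. Take a smooth partition of unity $\theta_0,\dots,\theta_k$ on $Y$ such that $u'$ is locally constant over a neighborhood of $\supp\theta_0$, and each other $\theta_i$ has compact support in an evenly covered disc. For $i\ge1$, mollify $(\theta_i\circ q)u'$ on one sheet over that disc and extend equivariantly. Add these maps to $(\theta_0\circ q)u'$ and normalize. The resulting tame fields agree with $u'$ near the punctures and approximate it in $C^1$ on compact sets, so their energies tend to $E(u')$.
\end{proof}

A harmonic map $U$ to a sphere satisfies $\Delta U=-|\nabla U|^2U$. We need an approximate form of this equation for almost minimizers.

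\begin{lemma}\label{lem:variation}
For every $\chi\in C_c^\infty(\D)$ there is a constant $C_\chi$ with the following property. If $U$ is a field of finite energy, $w$ is a unit vector and $F=\langle U,w\rangle$, then
\[
\left|\int_\D\left(\nabla\chi\cdot\nabla F-\chi F|\nabla U|^2\right)\right|\le C_\chi\sqrt{(1+E(U))(E(U)-E_*)} .
\]
\end{lemma}

\begin{proof}
Call the integral $I$. It is linear in $\chi$, so we may assume that $\chi$ is supported in a disc $B$ on which $q$ is injective. Put $W=\chi\,(w-FU)$ on $B$, extend it equivariantly to $\Gamma B$, and let it be zero elsewhere. Since $\|U\|=1$, the partial derivatives of $U$ are orthogonal to $U$. On $B$ we therefore have
\[
\langle\nabla U,\nabla W\rangle=\nabla\chi\cdot\nabla F-\chi F|\nabla U|^2,\qquad
|\nabla W|^2\le2|\nabla\chi|^2+4\chi^2|\nabla U|^2 .
\]
For the inequality we used $\|w-FU\|\le1$, $|F|\le1$ and $|\nabla F|\le|\nabla U|$. In particular $E(W)\le C_\chi^2(1+E(U))$ for a suitable $C_\chi$.

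As $W$ is orthogonal to $U$, we have $\|U+sW\|\ge1$ for all $s\in\R$. Radial projection to the unit sphere does not increase lengths outside the unit ball. Applying the definition of $E_*$ to the field $(U+sW)/\|U+sW\|$, we get
\[
E_*\le E(U)+2sI+s^2E(W)\qquad\text{for all }s\in\R .
\]
Hence $I^2\le E(W)(E(U)-E_*)$.
\end{proof}

\section{Tensor Products over Inverse Branches}

In this section we fix a tame field $u$ with representation $\pi$ on $\HH$. For $v\in L_n$ we put
\[
u_v=u\circ\psi_v,\qquad e_v=|\nabla u_v|^2 .
\]
The functions $|\nabla u|/q^\sharp$ and $\|\Delta u\|/(q^\sharp)^2$ descend to continuous functions of compact support on $Y$. Let $M\ge1$ be a bound for both. Since $\psi_v$ is holomorphic and $q\circ\psi_v=\phi_v$, on $D_r$ we have
\begin{equation}\label{eq:bounds}
|\nabla u_v|\le Ma_v(r),\qquad\|u_v-u_v(0)\|\le Ma_v(r),\qquad\|\Delta u_v\|\le Ma_v(r)^2 .
\end{equation}

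\subsection{Construction}
Let $\Sigma_n$ be the set of families $\xi=(\xi_v)_{v\in L_n}$ of unit vectors in $\HH$ with $\sum_v\|\xi_v-u_v(0)\|^2<\infty$. For $\xi,\eta\in\Sigma_n$ we have $\sum_v(1-\langle\xi_v,\eta_v\rangle)<\infty$. So the product in
\[
\Bigl\langle\bigotimes_v\xi_v,\bigotimes_v\eta_v\Bigr\rangle=\prod_{v\in L_n}\langle\xi_v,\eta_v\rangle
\]
converges. It is a positive semidefinite kernel on $\Sigma_n$, being a limit of finite products of such kernels. Let $\HH_n$ be the Hilbert space spanned by the vectors $\bigotimes_v\xi_v$ with these inner products. This is von Neumann's incomplete tensor product \cite{vN39}. If $f$ has finite degree, it is the ordinary tensor power.

By \eqref{eq:bounds} and Lemma~\ref{lem:branches}(1), the family $(u_v(z))_v$ lies in $\Sigma_n$ for every $z\in\D$. We define
\[
U_n\colon\D\to\HH_n,\qquad U_n(z)=\bigotimes_{v\in L_n}u_v(z).
\]
By the cocycle rule, $\Gamma$ acts on families of unit vectors by
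\[
(\gamma\xi)_{\gamma(v)}=\pi(\gamma_{|v})\xi_v .
\]
This action preserves $\sum_v\|\xi_v-\eta_v\|^2$. By \eqref{eq:section} it sends $(u_v(z))_v$ to $(u_v(\gamma z))_v$. So it preserves $\Sigma_n$ and defines a representation $\pi_n$ on $\HH_n$, for which $U_n$ is equivariant. By Lemma~\ref{lem:kernels} the group $K$ acts trivially, so $\pi_n$ is a representation of $G$.

\begin{lemma}\label{lem:energy}
The map $U_n$ is $C^1$, and $|\nabla U_n|^2=\sum_{v\in L_n}e_v$. Moreover, $E(U_n)\le E(u)$.
\end{lemma}

\begin{proof}
For finite $A\subset L_n$ put $u_A=\bigotimes_{v\in A}u_v$. The partial derivatives of $u_v$ are orthogonal to $u_v$, so the terms in the Leibniz rule are pairwise orthogonal and $|\nabla u_A|^2=\sum_{v\in A}e_v$. We view $u_A$ as a map $U_A$ to $\HH_n$ by inserting the constant factors $u_v(0)$ for $v\notin A$. As $A$ exhausts $L_n$, the maps $U_A$ converge pointwise to $U_n$.

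Let $B$ be finite and disjoint from $A$, and put $b=M(\sum_{v\in B}a_v(r)^2)^{1/2}$. On $D_r$ we have $|\nabla u_B|\le b$ and hence $\|u_B-u_B(0)\|\le b$. Up to constant unit factors,
\[
U_{A\cup B}-U_A=u_A\otimes(u_B-u_B(0)).
\]
On $D_r$ this difference has norm at most $b$ and gradient at most $b(1+M\sqrt{C_r})$. So the convergence holds in $C^1(D_r)$, which proves the first two claims.

Let $\Omega\subset\D$ be a Borel set that $q$ maps bijectively to $Y$. Each $\phi_v$ is injective on $\Omega$, and the sets $\phi_v(\Omega)$ for $v\in L_n$ partition $Y_n$. By conformal invariance of the Dirichlet integral,
\[
E(U_n)=\sum_{v\in L_n}\int_\Omega e_v=\sum_{v\in L_n}\mu_u(\phi_v(\Omega))=\mu_u(Y_n)\le E(u).\qedhere
\]
\end{proof}

The next lemma is the only place where the hypothesis on the monodromy group enters.

\begin{lemma}\label{lem:tempered}
If $\Mon(f)$ is amenable, then $\pi_n$ is tempered. Hence $U_n$ is a field.
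\end{lemma}

\begin{proof}
By Lemma~\ref{lem:levels} and Fact~\ref{fact:tempered}(3) and (4), it is enough to consider the restriction of $\pi_n$ to $HK/K$ for a finitely generated $H\le K_n$. By Lemma~\ref{lem:cyclic} there is a finite set $A\subset L_n$ such that the image $Q$ of $H$ under
\[
\gamma\mapsto(\gamma_{|v}K)_{v\notin A}\in G^{L_n\setminus A}
\]
is abelian. By Lemma~\ref{lem:kernels}, the sections embed $HK/K$ in $G^A\times Q$.

Write $\HH_n=\HH^{\otimes A}\otimes\HH'$, where $\HH'$ is the incomplete tensor product over $L_n\setminus A$. The group $H$ acts factor by factor, and it acts on $\HH'$ through a representation $\sigma$ of $Q$. So our representation is the restriction to $HK/K$ of the outer tensor product of $|A|$ copies of $\pi$ and $\sigma$. It is tempered by Fact~\ref{fact:tempered}(1) and (2).
\end{proof}

\subsection{Behavior on deep levels}
We now study the matrix coefficient
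\[
F_n(z)=\langle U_n(z),U_n(0)\rangle=\prod_{v\in L_n}k_v(z),\qquad k_v(z)=\langle u_v(z),u_v(0)\rangle .
\]

\begin{lemma}\label{lem:deep}
Let $0<r<1$.
\begin{enumerate}
\item There is a constant $C'_r$, independent of $u$, such that
\[
\limsup_{n\to\infty}\,\max_{D_r}|\nabla U_n|^2\le C'_rE(u).
\]
\item For large $n$ we have $F_n>0$ on $D_r$, and
\[
\Delta\log F_n+|\nabla U_n|^2=R_n
\]
in the sense of distributions on the interior of $D_r$. Here $R_n$ is continuous, and $\max_{D_r}|R_n|\to0$ as $n\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:branches}, for every $s<1$ and $k>2$ we have
\begin{equation}\label{eq:higher}
\sum_{v\in L_n}a_v(s)^k\to0\qquad(n\to\infty).
\end{equation}

(1) Every smooth map $h$ from a closed disc $B$ of center $z$ and radius $\rho$ to a Hilbert space satisfies
\[
|\nabla h(z)|^2\le C\Bigl(\rho^{-2}\int_B|\nabla h|^2+\rho^2\max_B\|\Delta h\|^2\Bigr)
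\]
with an absolute constant $C$. This follows from the Cauchy--Pompeiu formula for $\partial h$ on the circles around $z$, by averaging over the radius. Take $r'=(1+r)/2$, $\rho=r'-r$, $z\in D_r$ and $h=u_v$, and sum over $v\in L_n$. By \eqref{eq:mult} and conformal invariance, $\sum_v\int_{D_{r'}}e_v\le m(r')E(u)$. With \eqref{eq:bounds} and Lemma~\ref{lem:energy} we obtain
\[
\max_{D_r}|\nabla U_n|^2\le C\rho^{-2}m(r')E(u)+C\rho^2M^2\sum_{v\in L_n}a_v(r')^4 .
\]
The last sum tends to zero by \eqref{eq:higher}.

(2) Write $a_v=a_v(r)$, and let $n$ be so large that $Ma_v\le1$ for all $v\in L_n$. Differentiating $\|u_v\|^2=1$ gives $\langle\nabla u_v,u_v\rangle=0$ and $\langle\Delta u_v,u_v\rangle=-e_v$. So \eqref{eq:bounds} yields, on $D_r$,
\begin{align*}
1-k_v&=\tfrac12\|u_v-u_v(0)\|^2\le\tfrac12M^2a_v^2,\\
|\nabla k_v|&=|\langle\nabla u_v,u_v(0)-u_v\rangle|\le M^2a_v^2,\\
|\Delta k_v+e_v|&=|\langle\Delta u_v,u_v(0)-u_v\rangle|\le M^2a_v^3 .
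\end{align*}
In particular $\frac12\le k_v\le1$, and $\sum_v\log k_v$ converges uniformly on $D_r$. So $F_n>0$, and this series for $\log F_n$ can be differentiated term by term as a distribution. We have
\[
\Delta\log k_v+e_v=\frac{\Delta k_v+e_v}{k_v}-\frac{e_v(1-k_v)}{k_v}-\frac{|\nabla k_v|^2}{k_v^2}.
\]
The right hand side has absolute value at most $2M^2a_v^3+5M^4a_v^4\le7M^3a_v^3$. Let $R_n$ be its sum over $v\in L_n$. The claim follows from Lemma~\ref{lem:energy} and \eqref{eq:higher}.
\end{proof}

\section{Group Theoretic Properties}

\subsection{Amenability}

\begin{theorem}\label{thm:main}
Let $f$ be a post-singularly finite meromorphic map or, more generally, a holomorphic partial self-covering of a sphere with finitely many punctures. Then $\IMG(f)$ is amenable if and only if $\Mon(f)$ is amenable.
\end{theorem}

\begin{proof}
The group $\Mon(f)$ is a quotient of $\IMG(f)$, which gives one direction. Suppose that $\Mon(f)$ is amenable. As noted in section~2, we may assume that $|P|\ge3$ and $Y_1\ne Y$.

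Let $S\subset\Gamma$ be finite. Choose $r<r'<1$ with $\gamma(0)\in D_r$ for all $\gamma\in S$. Choose a smooth function $\chi\ge0$ that equals $1$ on $D_r$ and has compact support in the interior of $D_{r'}$.

Let $j\ge1$. By Lemma~\ref{lem:tame} there is a tame field $u$ with $E(u)\le E_*+1/j$. By Lemma~\ref{lem:deep} we can then choose $n$ so that $U=U_n$ and $F=F_n$ satisfy
\begin{equation}\label{eq:lip}
|\nabla F|^2\le|\nabla U|^2\le C'_r(E_*+1)+1\qquad\text{on }D_r,
\end{equation}
and so that on the interior of $D_{r'}$ we have $0<F\le1$ and
\[
\Delta\log F+|\nabla U|^2=R,\qquad|R|\le1/j .
\]
Since $\log F$ is $C^1$, we may test this equation against the $C^1$ function $\chi F$. This gives
\begin{equation}\label{eq:key}
\int\chi\,\frac{|\nabla F|^2}{F}=-\int\left(\nabla\chi\cdot\nabla F-\chi F|\nabla U|^2\right)-\int\chi FR .
\end{equation}
By Lemmas~\ref{lem:energy} and~\ref{lem:tempered}, the map $U$ is a field with $E(U)\le E_*+1/j$. So Lemma~\ref{lem:variation}, with $w=U(0)$, bounds the first integral on the right of \eqref{eq:key}. We conclude that
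\begin{equation}\label{eq:small}
\int_{D_r}|\nabla F|^2\le C_\chi\sqrt{\frac{E_*+2}{j}}+\frac1j\int\chi .
\end{equation}

Write $U^{(j)}$ and $F^{(j)}$ for the maps obtained from $j$. By \eqref{eq:lip}, the functions $F^{(j)}$ are uniformly Lipschitz on $D_r$, and $F^{(j)}(0)=1$. By \eqref{eq:small}, every uniform limit of a subsequence is constant. So $F^{(j)}\to1$ uniformly on $D_r$ by the Arzel\`a--Ascoli theorem. For $\gamma\in S$, equivariance now gives
\[
\|\gamma\cdot U^{(j)}(0)-U^{(j)}(0)\|^2=2-2F^{(j)}(\gamma(0))\to0 .
\]
The unit vectors $U^{(j)}(0)$ lie in tempered representations of $G$, so $G$ is amenable by Fact~\ref{fact:tempered}(5).
\end{proof}

\begin{corollary}\label{cor:rational}
The group $\IMG(f)$ is amenable if $f$ is a post-singularly finite map of one of the following kinds:
\begin{enumerate}
\item a rational map;
\item a rational function of $e^{cz}$, where $c\in\C^*$;
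\item an elliptic function.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case $\Mon(f)$ is finite. In the other two, $f$ is invariant under a discrete group $\Lambda$ of translations that has finitely many orbits on $L_1$, say $d$. The group $\Lambda$ acts freely on $L_1$ and commutes with the monodromy action. So $\Mon(f)$ embeds in the virtually abelian group $\Lambda\wr\Sym(d)$.
\end{proof}

A sub-hyperbolic rational map whose Julia set is the whole sphere is post-critically finite. Together with \cite{MNZ23}, Corollary~\ref{cor:rational} therefore gives amenability for all sub-hyperbolic rational maps.

\begin{example}
Let $\omega=e^{2\pi i/3}$ and $f(z)=1+(\omega-1)/z^3$. The critical points are $0$ and $\infty$, and $0\mapsto\infty\mapsto1\mapsto\omega\mapsto\omega$. Neither critical point is periodic, so the Julia set is $\Chat$. The orbifold has signature $(3,9,9)$, so $f$ is not a Latt\`es map. The group $\IMG(f)$ is amenable by Corollary~\ref{cor:rational}, whereas the criterion of \cite{MNZ23} does not apply to it.
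\end{example}

\subsection{Galois maps}
The class $\SG$ of \emph{elementary subexponentially amenable} groups is the smallest class that contains the groups of subexponential growth and is closed under subgroups, quotients, extensions and directed unions.

\begin{definition}
A transcendental meromorphic function $f$ is \emph{Galois} if its non-empty fibers are the orbits of a discrete group $\Lambda$ of orientation preserving isometries of $\C$.
\end{definition}

\begin{example}
For a M\"obius transformation $h$ and an invertible affine map $\ell$, the functions $h\circ\exp\circ\,\ell$, $h\circ\cos\circ\,\ell$ and $h\circ\wp\circ\ell$ are Galois. The first family contains the maps $\lambda e^z$ and $\lambda\tan z$. For instance, $f(z)=\pi i\tan z$ is post-singularly finite with $\PP(f)=\{0,\pi,-\pi\}$.
\end{example}

Let $f$ be Galois and post-singularly finite. Then $Y_1=\C\setminus f^{-1}(P)$ is connected and $f\colon Y_1\to Y$ is a regular covering of infinite degree. So $\Mon(f)\cong\Lambda$ acts freely on $L_1$. The set $P$ has at least three points. Otherwise it would have exactly two and $Y_1$ would be simply connected, although $Y_1$ is the complement in $\C$ of a discrete set containing $P\cap\C\ne\emptyset$. So the assumptions of section~2 hold.

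The infinite discrete group $\Lambda$ is virtually abelian and contains a non-trivial translation. The commutator of a non-trivial rotation and a non-trivial translation is a non-trivial translation. Hence every non-trivial normal subgroup of $\Lambda$ has an element of infinite order.

Put $G_n=K_n/K$. By Lemma~\ref{lem:kernels}, an element $g\in G_1$ has well-defined sections $g_{|v}\in G$ for $v\in L_1$, and they determine $g$. Let $\supp g=\{v\in L_1\colon g_{|v}\ne1\}$. The cocycle rule gives $\supp(aga^{-1})=a(\supp g)$ for $a\in G$.

\begin{lemma}\label{lem:support}
Every $g\in G_1$ has finite support. For each $v\in L_1$, the homomorphism $G_1\to G$, $g\mapsto g_{|v}$, is surjective.
\end{lemma}

\begin{proof}
Let $\gamma\in K_1$. The images of the segment $[0,\gamma(0)]$ under the maps $\phi_v$, $v\in L_1$, are loops that are carried to one another by $\Lambda$. So they have the same Euclidean diameter, and their base points $v$ tend to infinity. All but finitely many of them lie in Euclidean discs disjoint from $P$. For these $v$ we have $\gamma_{|v}=1$.

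The stabilizer of $v$ in $\Gamma$ is $K_1$. Under the natural identifications, the map $\gamma\mapsto\gamma_{|v}$ is the homomorphism $\pi_1(Y_1,v)\to\pi_1(Y,v)$ induced by inclusion. It is surjective, because $Y\setminus Y_1$ is contained in the union of $\{\infty\}$ and a discrete subset of $\C$, and loops can be moved off this set.
\end{proof}

The rest of the argument follows the pattern of \cite{GZ2002,Jus18,Rei24}.

\begin{lemma}\label{lem:normal}
The group $G$ has exponential growth. Every non-trivial normal subgroup of $G$ has a subgroup that surjects onto $G$.
\end{lemma}

\begin{proof}
Let $a\in G$ have an image of infinite order in $\Mon(f)$. All orbits of $a$ on $L_1$ are infinite. So every finite set $A\subset L_1$ satisfies $a^m(A)\cap A=\emptyset$ once $|m|$ is large.

By Lemma~\ref{lem:support} there is a non-trivial $h\in G_1$. For large $m$, the conjugates $h_i=a^{mi}ha^{-mi}$ have pairwise disjoint supports. The $2^k$ products $h_0^{\varepsilon_0}\cdots h_{k-1}^{\varepsilon_{k-1}}$ with $\varepsilon_i\in\{0,1\}$ are then distinct, and they have word length $O(k)$. So the growth is exponential.

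Let $N$ be a non-trivial normal subgroup, and let $n\ge0$ be maximal with $N\le G_n$. We use induction on $n$. If $n=0$, we can choose $a$ as above inside $N$. Fix $v\in L_1$. Given $g\in G$, choose $h\in G_1$ with $h_{|v}=g$. For large $m$ we have $v\notin a^m(\supp h)$, so the commutator $ha^mh^{-1}a^{-m}\in N\cap G_1$ has section $g$ at $v$. Thus $N\cap G_1$ surjects onto $G$.

If $n\ge1$, then by Lemma~\ref{lem:kernels} there is $v\in L_1$ such that the image $N_{|v}$ of $N$ lies in $G_{n-1}$ but not in $G_n$. This image is normal in $G$ by Lemma~\ref{lem:support}. By induction a subgroup of $N_{|v}$ surjects onto $G$, and so does its preimage in $N$.
\end{proof}

\begin{theorem}\label{thm:galois}
Let $f$ be a post-singularly finite Galois map. Then $\IMG(f)$ is amenable but not elementary subexponentially amenable.
\end{theorem}

\begin{proof}
Since $\Mon(f)$ is virtually abelian, Theorem~\ref{thm:main} gives amenability.

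Let $\SG_0$ be the class of groups whose finitely generated subgroups have subexponential growth. Let $\SG_{\alpha+1}$ consist of the extensions of one group in $\SG_\alpha$ by another and of the directed unions of groups in $\SG_\alpha$. At limit ordinals take unions. As in \cite{Cho80}, transfinite induction shows that each $\SG_\alpha$ is closed under subgroups and quotients. So the union of these classes is $\SG$.

Suppose that $G\in\SG_\alpha$ with $\alpha$ minimal. By Lemma~\ref{lem:normal} we have $\alpha\ne0$, so $\alpha=\beta+1$. The group $G$ is finitely generated, so it is not a directed union of groups in $\SG_\beta$. Hence it has a normal subgroup $N$ such that $N$ and $G/N$ lie in $\SG_\beta$. By minimality $N$ is non-trivial. But then Lemma~\ref{lem:normal} gives $G\in\SG_\beta$, a contradiction.
\end{proof}

\section{Outlook}

Theorem~\ref{thm:main} gives almost invariant vectors, but no bound on the entropy of random walks. We do not know whether the Liouville property, proved in \cite{MNZ23} when the Julia set is not the whole sphere, holds for all post-critically finite rational maps.

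The proof depends on the conformal invariance of the Dirichlet integral in dimension two, through Lemma~\ref{lem:energy}. It does not apply to contracting groups of larger conformal dimension, and it does not settle the amenability of contracting groups in general.

Finally, Theorem~\ref{thm:galois} uses that the monodromy group acts freely. We have not determined whether a post-singularly finite transcendental map that is not Galois can have an elementary subexponentially amenable iterated monodromy group.

\end{document}
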